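\documentclass[letterpaper,11pt,leqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\dR}{\mathbb R}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dT}{\mathbb T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sK}{\mathsf K}
\newcommand{\sW}{\mathsf W}
\newcommand{\eps}{\varepsilon}
\newcommand{\gl}{\lambda}
\newcommand{\gc}{\gamma}
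\newcommand{\gs}{\sigma}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Anderson transition for Lee-Yang zeroes]{Anderson transition for the Lee-Yang zeroes of the disordered Monomer-Dimer model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lee-Yang zeroes of the monomer-dimer model with independent random weights, and show that they undergo an Anderson transition in every dimension $d\ge2$. On every cylinder graph, and on $\dZ^d$ at strong disorder, the zeroes are localized: their local statistics are Poisson and the associated spectral measures are pure point. On $\dZ^d$ with weakly coupled chains and weak disorder they are delocalized: they are equally spaced, each of them is spread evenly over all the vertices, and the spectral measures are absolutely continuous. On the kagome lattice both behaviors occur, in different ranges of the fugacity, for a single i.i.d.\ law.
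\end{abstract}

\maketitle

\section{Introduction}

A monomer-dimer configuration on a finite graph $G$ is a set $\fm$ of pairwise disjoint edges, and the vertices it leaves uncovered are its monomers. Give each vertex an activity $a_v>0$ and each edge an activity $w_e>0$. At monomer fugacity $e^x$ the partition function is
\[
Z_G(x)=\sum_{\fm}\ \prod_{e\in\fm}w_e\prod_{v\notin\fm}e^xa_v .
\]
Heilmann and Lieb~\cite{HL} proved that this polynomial in $e^x$ vanishes only on the imaginary axis. Its zeroes, the Lee-Yang zeroes, determine the free energy and the law of the number of monomers.

Dey and Krishnan~\cite{DK} took the weights to be random and used the zeroes to prove central limit theorems on cylinder graphs. They observed that on a path the zeroes are the eigenvalues of a random Jacobi matrix, so that the theory of Anderson localization applies. They pointed out that wider cylinders have no such matrix, and asked about correlations and about lattices of higher dimension. At real fugacity the dimension turned out to play no role: Lam and Sen~\cite{LS} proved correlation decay and a central limit theorem on all graphs of bounded degree. We show that on the line of zeroes the dimension is decisive.

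The zeroes have a spectral meaning on every graph, through Godsil's tree of self-avoiding walks~\cite{God}. For unweighted lattices the spectral measure of this tree is the matching measure of Ab\'ert, Csikv\'ari and Hubai~\cite{ACH}. They showed that it has no atoms on $\dZ^d$ and expected it to be absolutely continuous; see also~\cite{BM}. With random weights the tree is a difficult object, since each weight is repeated along infinitely many of its branches. To our knowledge, neither its spectral type nor the local statistics of the zeroes was known on any of the graphs below other than the path.

For random Schr\"odinger operators, localization and Poisson statistics at strong disorder are due to Aizenman and Molchanov~\cite{AM} and Minami~\cite{Min}, among others. Two recent preprints~\cite{OA2,OA3} obtain pure point spectrum at every disorder on $\dZ^2$, and absolutely continuous spectrum at weak disorder for $d\ge3$. Equally spaced Lee-Yang zeroes are known for translation invariant spin models at first order transitions~\cite{BBCKK}, and on a hierarchical lattice~\cite{BLR}.

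In this article we prove that the zeroes of the disordered monomer-dimer model have both a localized and a delocalized phase. The transition differs from that of the Anderson model in two respects. It is already present in two dimensions, and the delocalized zeroes form a rigid lattice.

\subsection{Model}

Let $\cG$ be a cylinder graph $\dZ\times H$ with $H$ a finite graph, the lattice $\dZ^d$ with $d\ge2$, or the kagome lattice. The last is the line graph of the honeycomb lattice. Each of these consists of translates of a finite cell under $\dZ^d$, with $d=1$ for cylinders and $d=2$ for the kagome lattice. A \emph{box} is the subgraph induced by a rectangle of cells. We write $G_L$ for the box $[-L/2,L/2)^d$, with periodic boundary conditions if $d\ge 2$, and $N$ for its number of vertices.

The weights on $\cG$ are independent and take values in compact intervals, $a_v\in[a_-,a_+]$ and $w_e\in[w_-,w_+]$, with $a_-,w_->0$. The $a_v$ are identically distributed, and the law of $(w_e)$ is translation invariant. The graph $G_L$ inherits its weights from $\cG$. For the localization results we also assume that
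\begin{equation}\label{eq:D}
a_v\text{ has a density bounded by a constant }D.
\end{equation}

It is convenient to rotate the zeroes onto the real axis. For a finite graph $G$ let
\[
P_G(y)=\sum_{\fm}\ \prod_{e\in\fm}(-w_e)\prod_{v\notin\fm}y_v,
\qquad g_v^G=\frac{P_{G-v}}{P_G}=\partial_{y_v}\log P_G .
\]
If $e^x=i\gl$, then $Z_G(x)=i^{|G|}P_G(\gl a)$. By the \emph{zeroes} of $G$ we mean the real zeroes $\gl_1\le\dots\le\gl_{|G|}$ of $\gl\mapsto P_G(\gl a)$. We write $g_v^G(z)$ for the value at $y=za$.

Consider the tree of self-avoiding walks from $v$, and give a step along $uu'$ the weight $(w_{uu'}/a_ua_{u'})^{1/2}$. Let $m_v^G$ be the spectral measure of its weighted adjacency operator at the root. By Godsil's theorem,
\begin{equation}\label{eq:m}
a_vg_v^G(z)=\int\frac{m_v^G(dt)}{z-t},\qquad \sum_v m_v^G=\sum_j\delta_{\gl_j}.
\end{equation}
Thus $m_v^G(\{\gl_j\})$ is the share of the zero $\gl_j$ carried by $v$. It plays the part of the squared modulus of an eigenvector.

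The tree also defines $m_v=m_v^{\cG}$ and $g_v=g_v^\cG$ on the infinite graph. Each moment of $m_v$ depends on a finite neighborhood of $v$, so $m_v$ is the weak limit of $m_v^{G_L}$, and of $m_v^B$ as boxes $B$ increase to $\cG$. By the ergodic theorem the empirical measure of the zeroes of $G_L$ converges to $\rho$, the average of $\E m_v$ over a cell. We write $\varrho$ for the density of $\rho$.

\begin{definition}
The zeroes are \emph{localized} in an open set $I$ if the following hold.
\begin{enumerate}
\item Almost surely, every $m_v$ is pure point in $I$.
\item For almost every $\gl\in I$, the point process $\sum_j\delta_{N(\gl_j-\gl)}$ of $G_L$ converges in law to the Poisson process of intensity $\varrho(\gl)$.
\end{enumerate}
\end{definition}

\begin{definition}
The zeroes are \emph{delocalized} in a compact interval $K$ if $\rho$ has a continuous positive density near $K$, and almost surely the following hold as $L\to\infty$ along the multiples of a fixed integer.
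\begin{enumerate}
\item Every $m_v$ is absolutely continuous near $K$, with a continuous positive density.
\item Uniformly over the zeroes $\gl_j\in K$ of $G_L$, we have $N\varrho(\gl_j)(\gl_{j+1}-\gl_j)\to1$.
\item For a constant $C$ and large $L$, we have $C^{-1}\le N\,m_v^{G_L}(\{\gl_j\})\le C$ for all $v$ and all $\gl_j\in K$.
\end{enumerate}
\end{definition}

\subsection{Main results}

\subsubsection{Localization}
On a cylinder, any amount of disorder localizes the zeroes.

\begin{thm}[Cylinder graphs]\label{thm:cyl}
Assume~\eqref{eq:D}. On every cylinder graph the zeroes are localized in $\dR\setminus\{0\}$.
\end{thm}

\begin{thm}[Strong disorder]\label{thm:strong}
Assume~\eqref{eq:D}, and let $d_{\max}$ be the maximal degree of $\cG$. The zeroes are localized in $\{|\gl|>9d_{\max}^2D\sqrt{w_+}\}$.
\end{thm}

\subsubsection{Delocalization}
Our main result is that Theorem~\ref{thm:cyl} fails once the cross-section is infinite. We regard $\dZ^d$ as a family of chains parallel to the last axis. The zeroes of a single chain with unit weights fill $(-2,2)$.

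\begin{thm}[Delocalization on $\dZ^d$]\label{thm:Zd}
Let $d\ge2$ and let $K\subset(-2,2)\setminus\{0\}$ be a compact interval. There is $\eps_0>0$ such that the following holds for $0<\eps<\eps_0$. Suppose that $|a_v-1|\le\eps^2$, that $|w_e-1|\le\eps^2$ along the chains, and that $|w_e-\eps|\le\eps^2$ between the chains. Then the zeroes are delocalized in $K$.
\end{thm}

On the kagome lattice no anisotropy is needed, and the law of the vertex weights is arbitrary.

\begin{thm}[Delocalization on the kagome lattice]\label{thm:kag}
There is $\tau>0$ such that, if $|w_e-1|\le\tau$, the zeroes on the kagome lattice are delocalized in $[-\tau/a_+,\tau/a_+]$.
\end{thm}

Both theorems allow constant weights. So they also give absolute continuity, in the stated intervals, of the matching measures of anisotropic $\dZ^d$ and of the kagome lattice.

\subsubsection{The transition}

\begin{cor}[Anderson transition]\label{cor:main}\leavevmode
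\begin{enumerate}
\item[(a)] Let $d\ge2$, let $K\subset(0,2)$ be a nondegenerate compact interval, and let $\eps<\eps_0$. On $\dZ^d$ take $w_e=1$ along the chains, $w_e=\eps$ between them, and $a_v$ uniform on $[1,1+\Delta]$. Then $\rho(K)>0$ for all $\Delta>0$. The zeroes are delocalized in $K$ if $\Delta\le\eps^2$, and localized near $K$ if $\Delta>36d^2/\min K$.
\item[(b)] On the kagome lattice take $w_e=1$ and $a_v$ uniform on $[\kappa,1]$, with $0<\kappa<\min(1/2,\tau/288)$. The zeroes are delocalized in $[-\tau,\tau]$ and localized in $\{|\gl|>288\}$, and both sets have positive $\rho$-measure.
\end{enumerate}
\end{cor}

We do not locate the transition, and Theorem~\ref{thm:Zd} does not cover the isotropic lattice; see Section~\ref{sec:further}.

\subsection{Heuristics}

For localization, what matters is that $P_G$ is affine in each $y_v$ and has interlacing zeroes. These two facts replace rank one perturbation theory, and the arguments of~\cite{AM,Min,CGK,SW} can be adapted without a matrix.

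For delocalization, recall that on a chain with $\gl=2\cos k$ the polynomial is a sum of two complex conjugate waves, growing like $e^{\pm ikn}$. We treat these as the two phases of an Ising model with complex weights. Disorder creates domain walls. On a cylinder a wall has bounded cost, so walls proliferate. For $d\ge2$ the cost of a wall is proportional to its area.

Disorder also acts as a random field, which would normally destroy order in two dimensions. Here the two phases are conjugate, so the field changes only the argument of their ratio and never its modulus. A Peierls argument therefore works for each realization of the weights. It gives $P\approx2|\cZ^+|\cos\theta$ with a phase $\theta$ that grows at a self-averaging rate, and the zeroes of the cosine are equally spaced.

The expansion is that of Pirogov-Sinai theory~\cite{BK,FV}, and its use for locating zeroes follows~\cite{BBCKK}. The main task is to find the Ising model inside the monomer-dimer model.

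\subsection{Roadmap}
Section~\ref{sec:tech} collects the results we cite. Section~\ref{sec:loc} gives a criterion for localization and proves Theorem~\ref{thm:strong}. Section~\ref{sec:cyl} treats cylinders. Section~\ref{sec:contour} gives a criterion for delocalization. We verify it for the kagome lattice in Section~\ref{sec:kag} and for $\dZ^d$ in Section~\ref{sec:Zd}, where we also prove Corollary~\ref{cor:main}. Section~\ref{sec:further} lists open questions.

\section{Technical Results and Notation}\label{sec:tech}

Positive constants $c,C$ may change from line to line and never depend on $L$. We write $\cN_G(J)$ for the number of zeroes of $G$ in $J$, and $\partial_v$ for $\partial_{y_v}$.

\begin{lem}[Heilmann and Lieb~\cite{HL}]\label{lem:HL}
For $\Im z>0$ we have $\Im g_v^G(z)<0$ and
\begin{equation}\label{eq:rec}
\frac1{g_v^G(z)}=za_v-\Sigma_v^G(z),\qquad \Sigma_v^G=\sum_{u\sim v}w_{uv}\,g_u^{G-v}.
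\end{equation}
In particular $|g_v^G(z)|\le(a_-\Im z)^{-1}$. If $G$ is finite and $J$ is an interval, then $|\cN_G(J)-\cN_{G-v}(J)|\le1$.
\end{lem}

The recursion passes to infinite graphs by taking limits. Note that $\Sigma_v^G$ does not depend on $a_v$.

\begin{thm}[Guivarc'h and Raugi~\cite{GR}, Goldsheid and Margulis~\cite{GM}]\label{thm:GM}
Consider i.i.d.\ matrices with a compactly supported law on $GL(n,\dR)$. Let $\Gamma$ be the Zariski closure of the semigroup generated by the support; it is a group. Suppose that $\Gamma$ preserves no finite union of proper nonzero subspaces, and contains a matrix with a simple eigenvalue of strictly largest modulus. Then the two largest singular values of the product of the first $\ell$ matrices satisfy $s_2/s_1\to0$ almost surely as $\ell\to\infty$.
\end{thm}

For the contour expansion, two points of $\dZ^d$ or of a torus are \emph{adjacent} if they are at $\ell^\infty$ distance one, and connectedness refers to this relation. We write $\partial\gc$ for the set of points outside $\gc$ that are adjacent to it.

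\begin{lem}[See~{\cite[Appendix B]{FV}}]\label{lem:top}
If $d\ge2$ and $\gc\subset\dZ^d$ is finite and connected, then the part of $\partial\gc$ in any one component of $\dZ^d\setminus\gc$ is connected.
\end{lem}

A \emph{polymer} is a finite connected set $\gc$ together with a sign for each point of $\partial\gc$. At most $C^n$ polymers of size $n$ contain a given point, with $C=C(d)$. Two sets \emph{touch} if they intersect or are adjacent. Given activities $\sK(\gc)\in\mathbb C$ and a finite collection $\cC$ of polymers, let $\Xi(\cC)$ be the sum of $\prod\sK(\gc)$ over the families in $\cC$ of which no two members touch. A \emph{cluster} $X$ is a set of polymers that is connected under touching, and $\|X\|$ is their total size.

\begin{thm}[Koteck\'y and Preiss~\cite{KP}]\label{thm:KP}
Suppose $|\sK(\gc)|\le\delta^{|\gc|}$ with $\delta$ small, depending only on $d$. Then $\Xi(\cC)=\exp\sum_{X\subset\cC}\Phi(X)$, where the sum is over clusters and $\Phi(X)$ is a continuous function of the activities in $X$. For each point $x$,
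\[
\sum_{X\text{ touching }x}|\Phi(X)|\,e^{\|X\|}\le1 .
\]
\end{thm}

In particular, removing from $\cC$ the polymers that touch a set $S$ multiplies $\Xi(\cC)$ by a factor of modulus at most $e^{|S|}$.

\section{Fractional Moments and Poisson Statistics}\label{sec:loc}

We assume~\eqref{eq:D} in this section and the next. We write $\E_v$ for the expectation over $a_v$ alone.

\subsection{Averaging over one weight}

\begin{lem}\label{lem:avg}
Let $z=\gl+it$ with $\gl\ne0$ and $t>0$. For any subgraph $G$, finite or infinite,
\[
\E_v|g_v^G(z)|^{1/2}\le3(D/|\gl|)^{1/2},\qquad \E_v|\Im g_v^G(z)|\le C/|\gl| .
\]
Hence the measure $\E_vm_v^G$ has density at most $C/|\gl|$ on $\dR\setminus\{0\}$. If $G$ is finite and $J$ is an interval in a fixed compact subset of $\dR\setminus\{0\}$, then
\begin{equation}\label{eq:minami}
\E\,\cN_G(J)\le C|G||J|,\qquad \E\,\cN_G(J)(\cN_G(J)-1)\le C|G|^2|J|^2 .
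\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:rec}, $|g_v^G|\le|\gl a_v-\Re\Sigma_v^G|^{-1}$. The first bound follows, since $\E|a_v-b|^{-1/2}\le2\sqrt{2D}$ for every real $b$.

Put $\eta=ta_+-\Im\Sigma_v^G$ and $\kappa=a_-/a_+$. Then $\Im(1/g_v^G)\in[\kappa\eta,\eta]$, and so
\[
\E_v|\Im g_v^G|\le D\int_\dR\frac{\eta\,da}{(\gl a-\Re\Sigma^G_v)^2+\kappa^2\eta^2}=\frac{\pi D}{\kappa|\gl|}.
\]
Letting $t\to0$ in~\eqref{eq:m} bounds the density, and summing over $v$ gives the first part of~\eqref{eq:minami}.

For the second part we argue as in~\cite{CGK}. By interlacing,
\[
\cN_G(J)(\cN_G(J)-1)\le\sum_vm_v^G(J)\,\cN_{G-v}(J),
\]
and $\cN_{G-v}(J)$ does not depend on $a_v$.
\end{proof}

\subsection{A criterion for localization}

\begin{prop}\label{prop:loc}
Let $I\subset\dR\setminus\{0\}$ be open. Suppose that for each compact $K\subset I$ there are $c,C$ such that
\begin{equation}\label{eq:FM}
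\E\bigl|g_v^G(z)-g_v^B(z)\bigr|^{1/4}\le Ce^{-c\,\dist(v,\,G\setminus B)}
\end{equation}
whenever $\Re z\in K$, $0<\Im z<c$, $G$ is a box or one of the $G_L$, and $B\subset G$ is a box containing $v$. Then the zeroes are localized in $I$.
\end{prop}

\begin{proof}
\emph{Pure point spectrum.} Fix $v$ and a compact interval $K\subset I$. Let $B_r$ be the box of radius $r$ around $v$, and put $f_r=g_v^{B_{r+1}}-g_v^{B_r}$. Fatou's lemma gives $\E\int_K|f_r|^{1/4}\le Ce^{-cr}$. By Borel-Cantelli, almost surely, for almost every $\gl\in K$ we have $|f_r(\gl)|\le e^{-cr}$ for all large $r$.

The real rational function $f_r$ is either zero or takes each value at most $Cr^d$ times. Hence
\[
\int_{\{|f_r|\le e^{-cr}\}}|f_r'|\le Cr^de^{-cr},
\]
and so $\sum_r|f_r'(\gl)|<\infty$ for almost every $\gl\in K$. Now $a_v|(g_v^{B_r})'(\gl)|=\int(t-\gl)^{-2}m_v^{B_r}(dt)$. By weak convergence, $\int(t-\gl)^{-2}m_v(dt)$ is finite, and therefore $\Im g_v(\gl+is)=O(s)$ as $s\downarrow0$. The boundary values of $g_v$ are nonzero almost everywhere. So~\eqref{eq:rec} gives $\Im\Sigma_v(\gl+is)=O(s)$ for almost every $\gl\in K$.

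We finish as Simon and Wolff do~\cite{SW}. Write $\Sigma_v(z)=\int(z-t)^{-1}\nu(dt)$, where the finite measure $\nu$ does not depend on $a_v$. We have shown that $\mathcal A=\{\gl:\int(t-\gl)^{-2}\nu(dt)<\infty\}$ has full measure in $K$. Lemma~\ref{lem:avg} then gives $m_v(K\setminus\mathcal A)=0$ almost surely. For $\gl\in\mathcal A$ we have $1/g_v(\gl+is)=b+ib's+o(s)$ with $b$ real and $b'>0$. If $b=0$, then $\gl$ is an atom of $m_v$. Otherwise $\Im g_v(\gl+is)\to0$, and the set of such points is $m_v$-null.

\emph{Poisson statistics.} We follow~\cite{Min}. For almost every $\gl\in I$, the Poisson integral of $\rho$ has nontangential limit $\varrho(\gl)$; fix such a $\gl$. Divide $G_L$ into boxes $B$ with sides between $\sqrt L$ and $2\sqrt L$. Let $\xi$ and $\xi_B$ be the zero sets of $G_L$ and $B$, both rescaled by $t\mapsto N(t-\gl)$, and put $\xi'=\sum_B\xi_B$. For $\Im\zeta>0$ let $p_\zeta(t)=\Im(t-\zeta)^{-1}$. By~\eqref{eq:m},
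\[
\xi(p_\zeta)=-\frac1N\sum_va_v\Im g_v^{G_L}(z),\qquad z=\gl+\zeta/N,
\]
and $\xi'(p_\zeta)$ is the same sum with $G_L$ replaced by the box containing $v$.

Suppose $v\in B$ is at distance at least $\log^2L$ from the boundary of $B$. Since $|g|\le CN$, the bound~\eqref{eq:FM} gives
\[
\E|g_v^{G_L}(z)-g_v^B(z)|+\E|g_v^{\cG}(z)-g_v^B(z)|\le CN^{3/4}e^{-c\log^2L}\to0 .
\]
The other $o(N)$ vertices are negligible by Lemma~\ref{lem:avg}. Thus $\E|\xi(p_\zeta)-\xi'(p_\zeta)|\to0$ and $\E\xi(p_\zeta)\to\pi\varrho(\gl)$, locally uniformly in $\zeta$.

Let $f$ be continuous with compact support. As $s\downarrow0$, the mixtures $\pi^{-1}\int f(u)p_{u+is}\,du$ converge to $f$ in the norm $\sup|\cdot|/p_i$. Hence $\E|\xi(f)-\xi'(f)|\to0$ and $\E\xi'(f)\to\varrho(\gl)\int f$.

The $\xi_B$ are independent. For a bounded interval $J$, \eqref{eq:minami} gives $\max_B\E\xi_B(J)\to0$ and
\[
\sum_B\E\,\xi_B(J)(\xi_B(J)-1)\le C\sum_B|B|^2/N^2\to0 .
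\]
The Poisson limit theorem for null arrays applies to $\xi'$, and so to $\xi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:strong}}
Let $B$ be any induced subgraph of a finite graph $G$, and set $g_u^B=0$ for $u\notin B$. For $v\in B$, the recursion gives
\[
g_v^G-g_v^B=g_v^Gg_v^B\sum_{u\sim v}w_{uv}\bigl(g_u^{G-v}-g_u^{B-v}\bigr).
\]
The sum does not depend on $a_v$. By Cauchy-Schwarz and Lemma~\ref{lem:avg}, $\E_v|g_v^Gg_v^B|^{1/4}\le3(D/|\gl|)^{1/2}$. Therefore
\[
\E|g_v^G-g_v^B|^{1/4}\le3d_{\max}w_+^{1/4}(D/|\gl|)^{1/2}\max_{u\sim v}\E|g_u^{G-v}-g_u^{B-v}|^{1/4}.
\]
The prefactor is less than one in the stated range. Iterating $\dist(v,G\setminus B)$ times, and using Lemma~\ref{lem:avg} at the last step, proves~\eqref{eq:FM}.\qed

\section{Localization on Cylinder Graphs}\label{sec:cyl}

\subsection{Transfer matrices}
To each $j\in H$ attach a copy of $\mathbb C^2$, whose basis vectors $e_0,e_1$ stand for uncovered and covered. Let
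\[
c=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad
A(y,w)=\begin{pmatrix}y&1\\-w&0\end{pmatrix}=A(0,w)(1+yc).
\]
Write $c_j$ for $c$ acting on the $j$th factor. The transfer matrix of layer $t$ is
\begin{equation}\label{eq:T}
T_t=\Bigl(\bigotimes_{j}A(y_j,w_j)\Bigr)Q_t,\qquad Q_t=\prod_{jj'\in E(H)}(1-w_{jj'}c_jc_{j'}).
\end{equation}
All weights here belong to layer $t$, and $w_j$ is the weight of the edge from $(t,j)$ to $(t+1,j)$. The factor $Q_t$ places the dimers inside the layer. Then $A$ makes each uncovered vertex either a monomer or the left end of a dimer. So for a box with layers $p,\dots,q$ we have $P=e^{\mathsf T}T_q\cdots T_pe$, where $e=e_0^{\otimes H}$.

\begin{lem}\label{lem:buffer}
Let $z$ range over a compact subset of $\mathbb C\setminus\{0\}$, and let $\chi,\psi$ be complex unit vectors. Then $\E|\chi^{\mathsf T}T_{t+1}T_t\psi|^{-1/2}\le C$.
\end{lem}

\begin{proof}
The $c_j$ commute. So up to invertible factors on the left and right that do not involve the vertex variables, $T_{t+1}T_t$ is the tensor product of the matrices
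\[
(1+y_j'c)A(y_j,w_j)=\begin{pmatrix}y_j&1\\y_jy_j'-w_j&y_j'\end{pmatrix}.
\]
The coefficients of $1,y_j,y_j',y_jy_j'$ span all $2\times2$ matrices. Hence $\chi^{\mathsf T}T_{t+1}T_t\psi$ is a nonzero multi-affine polynomial in the $2|H|$ vertex activities. By compactness its largest coefficient is bounded below in modulus. For complex $\alpha,\beta$ we have $\E|\alpha a_v+\beta|^{-1/2}\le C\max(|\alpha|,|\beta|)^{-1/2}$. Apply this to one variable at a time.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cyl}}
Fix $z=\gl\in\dR\setminus\{0\}$. We first check the hypotheses of Theorem~\ref{thm:GM}. Fix edge weights in the support of their law. Each $y_j=\gl a_j$ ranges over an infinite set, so $\Gamma$ contains $T(y)$ for all real $y$. It therefore contains
\[
T(0)^{-1}T(y)=\bigotimes_j\begin{pmatrix}1&0\\y_j&1\end{pmatrix},\qquad
T(y)T(0)^{-1}=\bigotimes_j\begin{pmatrix}1&-y_j/w_j\\0&1\end{pmatrix}.
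\]
These generate the image of $SL(2,\dR)^{H}$. That group is connected, acts irreducibly, and contains $\operatorname{diag}(2,1/2)^{\otimes H}$. So Theorem~\ref{thm:GM} applies.

Let $M=M'\widehat T$ be a product of $\ell+2$ consecutive transfer matrices, where $\widehat T$ consists of the first two. For a unit vector $\psi$ we have $|M\psi|\ge s_1(M')|\chi^{\mathsf T}\widehat T\psi|$, where the unit vector $\chi$ depends only on $M'$. Also $\|\Lambda^2M\|\le Cs_1(M')s_2(M')$. By Lemma~\ref{lem:buffer} and Cauchy-Schwarz, for all unit vectors $\psi,\psi'$,
\[
\E\Bigl(\frac{\|\Lambda^2M\|}{|M\psi||M\psi'|}\Bigr)^{1/4}\le C\,\E\Bigl(\frac{s_2(M')}{s_1(M')}\Bigr)^{1/4}.
\]
Choose $\ell$ so that the right side is less than $1/2$ at $z=\gl$. By continuity this remains true in a complex neighborhood of $\gl$.

Put $\mathsf d(\psi,\psi')=|\psi\wedge\psi'|/(|\psi||\psi'|)\le1$. The display shows that each group of $\ell+2$ layers halves $\E\,\mathsf d^{1/4}$. As in Le Page's argument~\cite{LP}, two arbitrary vectors are thus brought to $\E\,\mathsf d^{1/4}\le Ce^{-cr}$ by $r$ layers. The same proof applies to the transposed products.

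Now let $v\in B\subset G$ and $r=\dist(v,G\setminus B)$. We may assume $r\ge3$ and $B\neq G$. Let $\widehat T$ be the product over two consecutive layers of $B$, one of which contains $v$. Then
\[
g_v^G=\frac{\chi^{\mathsf T}(\partial_v\widehat T)\psi}{\chi^{\mathsf T}\widehat T\psi},\qquad
g_v^B=\frac{\chi'^{\mathsf T}(\partial_v\widehat T)\psi'}{\chi'^{\mathsf T}\widehat T\psi'},
\]
with unit vectors that are independent of $\widehat T$. The vectors $\psi,\psi'$ either coincide or are images under at least $r-2$ common layers, and the same holds for $\chi,\chi'$. Adjusting phases, we may take $|\psi-\psi'|\le2\mathsf d(\psi,\psi')$ and $|\chi-\chi'|\le2\mathsf d(\chi,\chi')$. Hence
\[
|g_v^G-g_v^B|\le C\,\frac{\mathsf d(\psi,\psi')+\mathsf d(\chi,\chi')}{|\chi^{\mathsf T}\widehat T\psi|\,|\chi'^{\mathsf T}\widehat T\psi'|}.
\]
Lemma~\ref{lem:buffer} now gives~\eqref{eq:FM} near $\gl$. Compactness and Proposition~\ref{prop:loc} finish the proof.\qed

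\section{Conjugate Phases and Equally Spaced Zeroes}\label{sec:contour}

\subsection{A criterion for delocalization}
Let $d\ge2$. Tile $G_L$ by translates of a fixed rectangle of cells, called \emph{blocks}. They form a torus $\dT$. We write $\hat x$ for the block $x$ together with its neighbors. Each block carries a variable $\gs_x$ from a finite set. This set has an involution $\gs\mapsto-\gs$ and two distinguished elements $\pm$ that are exchanged by it.

Let $Y$ be a nondegenerate compact interval. Suppose that whenever all $y_v\in Y$,
\begin{equation}\label{eq:spin}
P_{G_L}(y)=\sum_\gs\prod_{x\in\dT}F_x(\gs).
\end{equation}
Here $F_x$ is a continuous function of $\gs$ on $\hat x$, and of $y$ and $w$ within a bounded distance of $x$. Up to translation it does not depend on $x$ or $L$.

A block $x$ is \emph{correct}, with sign $\pm$, if $\gs\equiv\pm$ on $\hat x$. A \emph{contour} is a component $\gc$ of the set of incorrect blocks, together with the signs on $\partial\gc$. Its weight $\sW(\gc)$ is the sum of $\prod_{x\in\gc}F_x(\gs)$ over the values of $\gs$ on $\gc$ that satisfy two conditions: every block of $\gc$ is incorrect, and every block adjacent to a block of $\partial\gc$ equals the sign of that block. We assume the following, with constants $\beta\ge1$ and $\delta>0$.
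\begin{itemize}
\item[(H1)] Each $y_v$ enters exactly one factor $F_{x(v)}$, which is affine in it.
\item[(H2)] $F_x(-\gs)=\overline{F_x(\gs)}$.
\item[(H3)] $\phi_x:=F_x(+)\neq0$, $\ |\partial_v\log\phi_{x(v)}|\le\beta$, and $\Im\partial_v\log\phi_{x(v)}\le-1/\beta$.
\item[(H4)] For large $L$, both $|\sW(\gc)|$ and $|\partial_v\sW(\gc)|$ are at most $\delta^{|\gc|}\prod_{x\in\gc}|\phi_x|$.
\end{itemize}

\begin{prop}\label{prop:deloc}
There is $\delta_0=\delta_0(d,\beta)$ with the following property. Assume \textup{(H1)--(H4)} with $\delta\le\delta_0$. Let $J$ be an open interval such that $\gl a_v\in Y$ almost surely for $\gl\in J$. Then the zeroes are delocalized in every compact subinterval of $J$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:deloc}}
Steps 1 to 3 are deterministic.

\emph{Step 1: the two phases.} Call a contour \emph{small} if its diameter is less than a quarter of the shortest side of $\dT$, and \emph{large} otherwise. The complement of a small contour consists of an exterior and some holes. By Lemma~\ref{lem:top}, the sign on $\partial\gc$ is constant in each of these. Call $\gc$ positive if the exterior sign is $+$.

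Let $\Lambda$ be $\dT$, or a hole of a small contour, or a component of the complement of a family of large contours. Consider the configurations on $\Lambda$ whose contours are small and do not touch $\dT\setminus\Lambda$, and whose sign outside the contours and their holes is $\pm$. Let $\cZ^\pm(\Lambda)$ be their total weight. By (H2),
\begin{equation}\label{eq:conj}
\cZ^-(\Lambda)=\overline{\cZ^+(\Lambda)}.
\end{equation}
Let $\cC(\Lambda)$ be the set of small positive contours in $\Lambda$ that do not touch $\dT\setminus\Lambda$. We claim that
\begin{equation}\label{eq:polymer}
\cZ^+(\Lambda)=\Xi(\cC(\Lambda))\prod_{x\in\Lambda}\phi_x\ne0,\qquad
\sK(\gc)=\frac{\sW(\gc)}{\prod_{x\in\gc}\phi_x}\prod_{\Lambda'}\frac{\cZ^-(\Lambda')}{\cZ^+(\Lambda')},
\end{equation}
where $\Lambda'$ runs over the holes of $\gc$ with sign $-$.

We use induction on $|\Lambda|$. Fix the outermost contours and sum over the configurations in their holes. In each hole of sign $-$, write $\cZ^-=(\cZ^-/\cZ^+)\cZ^+$. Then expand $\cZ^+$ in every hole by the induction hypothesis. This gives the identity. By~\eqref{eq:conj} each ratio has modulus one, so $|\sK(\gc)|\le\delta^{|\gc|}$. Theorem~\ref{thm:KP} now shows that $\Xi\neq0$.

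\emph{Step 2: derivatives.} Put $h_v(\Lambda)=\partial_v\log\cZ^+(\Lambda)$ for $x(v)\in\Lambda$. Differentiating~\eqref{eq:polymer} gives
\begin{equation}\label{eq:h}
h_v(\Lambda)=\partial_v\log\phi_{x(v)}+\sum_{\gc\in\cC(\Lambda)}\partial_v\sK(\gc)\,
\exp\Bigl(-\sum_{X\subset\cC(\Lambda),\ X\text{ touching }\gc}\Phi(X)\Bigr).
\end{equation}
Only contours that contain or surround $x(v)$ contribute, and at most $C^n$ of them have size $n$. Assume inductively that $|h_v|\le2\beta$ for smaller regions. Then (H3), (H4) and~\eqref{eq:conj} give $|\partial_v\sK(\gc)|\le6\beta\delta^{|\gc|}$. The exponential in~\eqref{eq:h} has modulus at most $e^{|\gc|}$. So for small $\delta_0$ the series is at most $1/(2\beta)$ in modulus, and
\begin{equation}\label{eq:hb}
|h_v(\Lambda)|\le2\beta,\qquad\Im h_v(\Lambda)\le-1/(2\beta).
\end{equation}
This closes the induction.

Write $h_v=h_v(\dT)$. Restricting~\eqref{eq:h} to contours and clusters within distance $r$ of $x(v)$ changes it by at most $Ce^{-cr}$, again by Theorem~\ref{thm:KP}. The restricted expression is a continuous function of finitely many weights. Letting $r\to\infty$ defines a function $h_v^\infty$ of the weights on $\cG$. It is covariant under translations by blocks and is a uniform limit of continuous local functions. Moreover $|h_v-h_v^\infty|\le Ce^{-cr}$ if $v$ is at distance $r$ from the boundary of $[-L/2,L/2)^d$.

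\emph{Step 3: large contours.} Write $\cZ^\pm=\cZ^\pm(\dT)$. Then $P_{G_L}=\cZ^++\cZ^-+\mathcal R$, where $\mathcal R$ collects the configurations with a large contour.

Fix the large contours. No hole of a small contour meets them. So the sum over the small contours gives a factor $\cZ^+(\Lambda)$ or $\cZ^-(\Lambda)$ for each component $\Lambda$ of their complement. By~\eqref{eq:conj} we may take all these signs to be $+$ when we estimate the modulus. The product of the $\Xi(\cC(\Lambda))$ is $\Xi(\cC(\dT))$ with the polymers touching the large contours removed. Hence
\[
|\mathcal R|\le|\cZ^+|\Bigl(\exp\sum_{\gc\text{ large}}(e\delta)^{|\gc|}-1\Bigr)\le Ce^{-cL}|\cZ^+|.
\]
By (H1), $\mathcal R$ is affine in each $y_v$. By~\eqref{eq:hb}, $|\cZ^+|$ changes by a bounded factor as $y_v$ moves through $Y$. So $|\partial_v\mathcal R|\le Ce^{-cL}|\cZ^+|$ as well. With $\theta$ a continuous argument of $\cZ^+$, we conclude that
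\begin{equation}\label{eq:cos}
P_{G_L}=2|\cZ^+|(\cos\theta+\mathcal E),\qquad|\mathcal E|+|\partial_v\mathcal E|\le Ce^{-cL},\qquad\partial_v\theta=\Im h_v .
\end{equation}

\emph{Step 4: the zeroes.} Set $y=\gl a$. Then $\theta'(\gl)=\sum_va_v\Im h_v$. Let $\varrho(\gl)$ be the average over a block of $-\pi^{-1}\E[a_v\Im h_v^\infty]$. It is continuous, and it is positive by~\eqref{eq:hb}. By Step 2, the ergodic theorem and equicontinuity in $\gl$, almost surely
\[
-\theta'(\gl)/(\pi N)\to\varrho(\gl)\quad\text{locally uniformly on }J.
\]
By~\eqref{eq:cos}, zeroes can occur only where $\theta$ is within $Ce^{-cL}$ of $\pi/2+\pi\dZ$. There $\cos\theta+\mathcal E$ is strictly monotone in $\gl$. So each passage of $\theta$ through $\pi/2+\pi\dZ$ produces exactly one zero, and this zero is simple. It follows that $N\varrho(\gl_j)(\gl_{j+1}-\gl_j)\to1$ uniformly, and that $\varrho$ is the density of $\rho$.

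Taking the residue in~\eqref{eq:m} and using~\eqref{eq:cos}, we get
\[
m_v^{G_L}(\{\gl_j\})=\frac{a_v\partial_vP_{G_L}}{\sum_ua_u\partial_uP_{G_L}}=(1+o(1))\,\frac{-a_v\Im h_v(\gl_j)}{\pi N\varrho(\gl_j)},
\]
uniformly in $v$ and $j$. By~\eqref{eq:hb} this is of order $1/N$. For fixed $v$ we sum over $j$ and recognize a Riemann sum. The limit $m_v$ therefore has the continuous positive density $-\pi^{-1}a_v\Im h_v^\infty$ on $J$.\qed

\section{Delocalization on the Kagome Lattice}\label{sec:kag}

Each edge of the kagome lattice lies in one triangle, and each vertex lies in two. The triangles are the sites of the honeycomb lattice. For a triangle $t=\{u,u',v\}$ put $b_{t,v}=(w_{uv}w_{u'v}/w_{uu'})^{1/2}$, so that $b_{t,u}b_{t,v}=w_{uv}$.

\begin{lem}\label{lem:ising}
Let the $\gs_t$ be independent uniform signs, and let $t(v),t'(v)$ be the two triangles at $v$. Then
\[
P_{G_L}(y)=\E_\gs\prod_v\bigl(y_v+i\gs_{t(v)}b_{t(v),v}+i\gs_{t'(v)}b_{t'(v),v}\bigr).
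\]
\end{lem}

\begin{proof}
On expanding the product, each vertex chooses either $y_v$ or one of its triangles. A term survives the average exactly when every triangle is chosen by none or by two of its vertices. Such terms correspond to matchings, and a pair $u,v$ contributes $-w_{uv}$.
\end{proof}

This is a discrete form of the Gaussian representation used in~\cite{ACM}. Without monomers, the description of kagome dimers by Ising variables is well known~\cite{MSP,WW}.

\subsection{Proof of Theorem~\ref{thm:kag}}
Take the blocks to be the cells, each with two triangles and three vertices, and take $Y=[-2\tau,2\tau]$. Let $F_x$ be $1/4$ times the product of the three factors in Lemma~\ref{lem:ising} that belong to $x$. Then (H1) and (H2) are clear. Also $\partial_v\log\phi_{x(v)}=-i/2+O(\tau)$, so (H3) holds with $\beta=3$.

Call $v$ a \emph{wall} if its two triangles have opposite signs. The factor of a wall is $O(\tau)$, and the factor of any other vertex has the same modulus as in the state $+$. If $x$ is incorrect, then $\hat x$ contains a wall, and the block of that wall lies in the same contour. So a configuration counted in $\sW(\gc)$ has at least $|\gc|/9$ walls.

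It also has at least two walls. This is clear if $|\gc|\ge18$. Otherwise $\gc$ is small, and we extend the configuration by constants to the exterior and the holes. We obtain a finite nonempty set of honeycomb sites of one sign, and at least three edges leave such a set.

A derivative $\partial_v$ removes at most one small factor. Hence $\sW(\gc)$ and $\partial_v\sW(\gc)$ are at most $C^{|\gc|}\tau^{|\gc|/18}\prod_{x\in\gc}|\phi_x|$ in modulus. This gives (H4) for small $\tau$, and Proposition~\ref{prop:deloc} applies.\qed

\section{Delocalization on $\dZ^d$}\label{sec:Zd}

Fix $\gl_*=2\cos k\in K$, so that $k\in(0,\pi)\setminus\{\pi/2\}$. Let $Y=[\gl_*-5\eps^2,\gl_*+5\eps^2]$. If $|\gl-\gl_*|<\eps^2$, then $\gl a_v\in Y$. Finitely many such windows cover $K$, so it suffices to verify (H1)--(H4) on $Y$. Constants in this section depend only on $d$ and $K$.

We call the last coordinate time. With $H$ the transverse torus in~\eqref{eq:T}, we have $P_{G_L}=\operatorname{Tr}\prod_tT_t$.

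\subsection{Removing the oscillating terms}
The matrix $A_*=A(\gl_*,1)$ has eigenvectors $f_\pm=(1,-e^{\mp ik})^{\mathsf T}$, with eigenvalues $e^{\pm ik}$. From now on, matrix entries refer to the product basis of the $f_\pm$, which is indexed by spins $s_j=\pm1$. Since $f_-=\overline{f_+}$, an operator that is real in the original basis satisfies
\begin{equation}\label{eq:real}
M(-s,-r)=\overline{M(s,r)}.
\end{equation}
Let $U=\bigotimes_jA_*$, which is now diagonal with entries of modulus one. We have $cf_\pm=\alpha(f_+-f_-)$, where $\alpha=1/(2i\sin k)$. So for a transverse bond $b=jj'$,
\[
-\eps c_jc_{j'}=\eta R_b,\qquad \eta=\frac{\eps}{4\sin^2k},\qquad R_b(s_js_{j'},\,r_jr_{j'})=s_js_{j'}.
\]
Let $R_b^0$ consist of the entries of $R_b$ with $s_j+s_{j'}=r_j+r_{j'}$, and put $H_b=1+\eta R_b^0$. This operator multiplies a pair of equal spins by $1+\eta$. It keeps a pair of opposite spins with amplitude $1-\eta$, and exchanges it with amplitude $-\eta$. Thus $H_b$ favors equal spins, as an anisotropic Heisenberg ferromagnet does; compare~\cite{Ken}. The remaining entries of $R_b$ are just as large, but they oscillate in time. We remove them by a conjugation, in the spirit of~\cite{DFFR}.

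A \emph{gate} is an operator that is real in the original basis and acts on a set of sites of bounded diameter. A \emph{layer} is a product of gates with disjoint supports. A \emph{circuit} is a product of boundedly many layers. We call a circuit \emph{negligible} if all its gates are $1+O(\eps^2)$. All arrangements into layers are chosen to be periodic in space.

\begin{lem}\label{lem:normal}
There is an invertible circuit $S$, independent of $t$, $y$ and $w$, such that
\[
S^{-1}T_tS=U\,E_t\prod_bH_b .
\]
The last product is arranged in $2(d-1)$ layers, and $E_t$ is negligible. Each $y_v$ enters exactly one gate of $E_t$, which is affine in $y_v$ with derivative $c_j+O(\eps)$ if $v=(j,t)$.
\end{lem}

\begin{proof}
We use two facts about circuits whose gates are $1+O(\eps)$.

First, conjugating a negligible circuit by such a circuit gives a negligible circuit. Indeed, each conjugated gate is $1+O(\eps^2)$ and has bounded support. The gates coming from one layer commute, so they can be sorted into boundedly many layers.

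Second, if $X$ and $X'$ are layers, then $X'^{-1}XX'=XE$ with $E$ negligible. By the first fact it suffices to prove this when the gates $X_i$ of $X$ are far apart. In that case $E$ is the product of the gates $X_i^{-1}X'^{-1}X_iX'=1+O(\eps^2)$, which have disjoint supports.

So, at the price of a negligible circuit on the left, we may reorder layers and change gates by $O(\eps^2)$.

Conjugation by $U$ multiplies the $(s,r)$ entry of an operator on $b$ by $e^{ikn}$, where $n=r_j+r_{j'}-s_j-s_{j'}$. The entries of $R_b-R_b^0$ have $n\in\{\pm2,\pm4\}$, and then $e^{ikn}\ne1$ because $k\ne\pi/2$. Dividing these entries by $e^{ikn}-1$ gives an operator $X_b$ that satisfies~\eqref{eq:real} and
\[
U^{-1}X_bU-X_b=R_b-R_b^0 .
\]
Put $S=\prod_b(1+\eta X_b)$ and $S_1=U^{-1}SU$. Write $T_t=UV_tQ_t$, where $V_t=\bigotimes_jA_*^{-1}A(y_j,w_j)$ is negligible. Then
\[
S^{-1}T_tS=U\,(S_1^{-1}V_tS_1)\,(S_1^{-1}Q_tS).
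\]
In the last bracket, bring together the three gates on each bond. Their product is
\[
1+\eta(-U^{-1}X_bU+R_b+X_b)+O(\eps^2)=H_b+O(\eps^2).
\]
This proves the factorization. The variable $y_v$ enters only the gate $S_1^{-1}A_*^{-1}A(y_v,w_j)S_1$, and $A_*^{-1}\partial_yA=c$.
\end{proof}

\subsection{The spin model}
Expand $\operatorname{Tr}\prod_tS^{-1}T_tS$ by inserting a spin configuration between every two consecutive layers. We call each such position a \emph{level}, and a choice of spins at all levels a \emph{history}. A site that is idle in a layer receives an identity gate.

Let $\ell$ be a large integer that exceeds the diameters of the gates and is a multiple of all the spatial periods. We will choose $\ell$ first and $\eps_0$ afterwards. The blocks have side $\ell$ in the transverse directions and length $\lceil\ell/\eps\rceil$ in time. The variable $\gs_x$ consists of all the spins in $x$, and $\gs_x=\pm$ means that they all equal $\pm1$. Assign each gate, in a periodic way, to a block containing one of its output spins. Let $F_x$ be the product of the matrix entries of the gates assigned to $x$.

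This gives~\eqref{eq:spin}. Hypothesis (H1) follows from Lemma~\ref{lem:normal}, and (H2) from~\eqref{eq:real}. Also
\[
\partial_v\log\phi_{x(v)}=\alpha+O(\eps)=-\frac{i}{2\sin k}+O(\eps),
\]
so (H3) holds with a constant $\beta$ that does not depend on $\ell$. It remains to prove (H4).

\begin{lem}[Peierls bound]\label{lem:peierls}
There are $c,C$ such that for each large $\ell$, and all $\eps$ small depending on $\ell$, hypothesis \textup{(H4)} holds with $\delta=Ce^{-c\ell}$.
\end{lem}

\begin{proof}
Divide each gate by the modulus of its all-plus diagonal entry. This accounts for the factor $\prod|\phi_x|$. In a history, we distinguish three kinds of events:
\begin{itemize}
\item a \emph{hop}, when a gate $H_b$ exchanges two opposite spins;
\item a \emph{stay}, when a gate $H_b$ keeps two opposite spins;
\item a \emph{fault}, when a gate of $E_t$ uses an off-diagonal entry.
\end{itemize}
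Only hops and faults change spins. Give a reward of $3/2$ to each hop, $1+\eta/4$ to each stay, and $e^\ell$ to each fault. The reward of a history is the product of the rewards of its events. We show that the total rewarded weight is moderate, while every history has a large reward.

\emph{The total rewarded weight.} Replace each normalized entry by its modulus times its reward. The columns of $U$ then sum to one. The columns of $H_b$ sum to at most one, because
\[
\frac{(1-\eta)(1+\eta/4)+3\eta/2}{1+\eta}\le1 .
\]
The columns of a gate of $E_t$ sum to at most $1+Ce^\ell\eps^2$, and each block has at most $C\ell^d/\eps$ such gates.

In $\sW(\gc)$, the only free spins lie in blocks of $\gc$ that are not adjacent to $\partial\gc$. Each of them is an output of a gate assigned to $\gc$. For large $L$ there is a level with at most $|\gc|$ free spins, because the number of slabs of blocks in the time direction exceeds $\ell^{d-1}$. Fix the spins at this level and drop the periodicity constraint in time. Sum over the other spins one layer at a time, starting from the last. The total rewarded weight is at most
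\begin{equation}\label{eq:total}
2^{|\gc|}\exp\bigl(Ce^\ell\ell^d\eps|\gc|\bigr)\le4^{|\gc|}
\end{equation}
once $\eps$ is small.

\emph{The reward of a history.} Call a transverse bond at a given level a \emph{wall} if its spins are opposite. Let $x\in\gc$. The spins in $\hat x$ are not all equal, and a hop is always preceded by a wall. So there is a wall or a fault in $\hat x$.

Given a wall, follow it backwards in time. Across one layer there are three possibilities. The wall may persist. One of its spins may have been changed by a fault, and then we stop. Or one of its spins may have been changed by a hop, and then we move to the bond of that hop, which was a wall just before it. We also stop after $\ell$ hops, or after $\lceil\ell/\eps\rceil$ time steps.

In the last case at least $\ell/(2\eps)$ full time steps pass without a hop of the traced wall. Each of them contains a stay on its bond. Since $\eta\ge\eps/4$, in all three cases we have found events with total reward at least $e^{c\ell}$. These events lie in $\gc$, because we moved through adjacent incorrect blocks. They lie within distance $5$ of $x$.

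Choose a maximal set of blocks of $\gc$ at mutual distances greater than $10$. Its size $n$ is at least $c|\gc|$, and the events found for different blocks are distinct. So every history has reward at least $e^{c\ell n}$. Together with~\eqref{eq:total}, this bounds $\sW(\gc)$.

\emph{The derivative.} In $\partial_v\sW(\gc)$, one gate is replaced by its derivative, whose entries are bounded. We give this gate no reward. Then~\eqref{eq:total} changes by a constant factor. At most one of the $n$ traces ends at this gate, so the reward is at least $e^{c\ell(n-1)}$. This suffices if $n\ge2$.

If $n=1$, then $\gc$ is small, and we extend the history by constants to its exterior and holes. The extended history is constant in space, with the same sign, before and after $\gc$. Suppose it has no fault except at the differentiated gate. Then it stays constant until that gate, and from then on the number of spins of each sign is conserved. So it is constant throughout, which is impossible. Hence there is a rewarded fault, and the reward is at least $e^\ell$.
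\end{proof}

\subsection{Proof of Theorem~\ref{thm:Zd}}
Choose $\ell$ so that $Ce^{-c\ell}\le\delta_0(d,\beta)$, and then choose $\eps_0$ by Lemma~\ref{lem:peierls}. The blocks do not depend on $\gl_*$. Proposition~\ref{prop:deloc} applies in each window, and the windows cover $K$.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
The localization and delocalization statements follow from Theorems~\ref{thm:strong}, \ref{thm:Zd} and~\ref{thm:kag}. In (a) we have $D=1/\Delta$ and $d_{\max}=2d$. In (b) we have $D\le2$ and $d_{\max}=4$. It remains to show that the localized regions carry zeroes.

Let $a_0$ be in the support of the law of $a_v$. Let $J$ be an open interval, with $0\notin\overline J$, that has positive mass in the model with $a\equiv a_0$. In that model, a large box $B$ has more zeroes in $J$ than it has neighboring vertices outside. By continuity this remains true with positive probability for the random weights. So it holds for a positive fraction of a family of well separated translates of $B$ in $G_L$.

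Delete the outer neighbors of these translates, which splits them off from the graph. By Lemma~\ref{lem:HL}, each deleted vertex changes $\cN(J)$ by at most one. Hence $\cN_{G_L}(J)\ge cN$ for large $L$. Since $\rho$ has no atoms away from zero, $\rho(J)>0$.

For (a), take $a_0=1$ and let $J$ be the interior of $K$. For (b), take $a_0=\kappa$ and $J=(288,\tau/\kappa)$. Theorems~\ref{thm:Zd} and~\ref{thm:kag} show that $J$ has positive mass when $a\equiv a_0$.\qed

\section{Further Questions}\label{sec:further}

\subsection{The Isotropic Lattice}
We expect Theorem~\ref{thm:Zd} to hold when all edge weights are close to one. Proposition~\ref{prop:deloc} would apply if the two phases could be identified on some finite scale. The point $\gl=0$ is special on bipartite lattices. There the terms of $R_b$ that flip two equal spins no longer oscillate, and Lemma~\ref{lem:normal} fails.

\subsection{The Mobility Edge}
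In Corollary~\ref{cor:main}(b) we do not know whether a single value of $|\gl|$ separates the two phases, or what the statistics of the zeroes are there. On $\dZ^d$ at weak disorder we expect localization near the ends of the support of $\rho$, which would give coexistence in that model too.

\subsection{Unbounded Weights}
Our Peierls bound holds for every realization of the weights, and this requires the edge disorder to be uniformly small. For Gaussian $\log w_e$ of small variance, rare regions violate it. The identity~\eqref{eq:conj} is unaffected, so a multi-scale version of the argument may succeed.

\end{document}
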